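\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{framework}[theorem]{Framework}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Mean}{\mathbb M}
\newcommand{\one}{\mathbf 1}
\newcommand{\Res}{\mathcal G}
\newcommand{\sh}{\mathsf t}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\R}[1]{(\mathrm R_{#1})}
\newcommand{\RR}[1]{(\mathrm{RR}_{#1})}
\newcommand{\D}[1]{(\mathrm D_{#1})}
\DeclareMathOperator{\rad}{rad}
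\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Dom}{Dom}

\title{Riesz transform on periodic spaces:\\ every critical exponent occurs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Riesz transform on Cayley graphs, periodic cable systems and regular coverings of closed Riemannian manifolds. For each $p_*\in(2,\infty)$ we construct a two-generated solvable group $G$ with the following property. On every such space with group $G$, whatever the generating set or the metric, the Riesz inequality holds for an exponent $p\geq2$ if and only if $p<p_*$, and the reverse Riesz inequality holds for an exponent $q\leq2$ if and only if $q>p_*/(p_*-1)$. The main step is a resolvent estimate with the optimal exponent, proved without volume doubling or pointwise heat kernel bounds. As an application, every interval $(1,p_*)$ with $2<p_*<\infty$ is the exact range of boundedness of the Riesz transform on some regular covering of a closed surface of genus two.
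\end{abstract}

\tableofcontents

\section{Introduction}
On $\mathbb R^n$, the norms $\norm{\nabla u}_p$ and $\norm{(-\Delta)^{1/2}u}_p$ are equivalent for all $p\in(1,\infty)$. Strichartz \cite{Str83} asked how much of this survives on a complete Riemannian manifold. R.~Chen, Jiang, Li and Li \cite{CJLL26} recently proved that the Riesz transform $\nabla(-\Delta)^{-1/2}$ is bounded on $L^p$ for $1<p\leq2$ on every complete non-compact manifold. By interpolation, each such manifold has a \emph{critical exponent} in $[2,\infty]$: the Riesz transform is bounded below it and unbounded above it.

The critical exponent is infinite under non-negative Ricci curvature \cite{Bak87}, and under suitable pointwise gradient estimates for the heat semigroup \cite{ACDH04,CDLY26}. Finite values larger than $2$ occur on cones \cite{Li99}, on manifolds with several Euclidean ends \cite{CCH06}, and in weighted one-dimensional models \cite{HS09}; see \cite{He26} for recent results. In each of these examples the obstruction is located at a distinguished place, such as a tip or a neck.

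A space with a cocompact group action has no distinguished place, and one expects the group to decide the answer. The following results are known.
\begin{itemize}[leftmargin=*]
\item For groups of polynomial growth, the Riesz transform is bounded for all $p\in(1,\infty)$. This is due to Alexopoulos \cite{Ale02} for Cayley graphs and to Dungey \cite{Dun04} for coverings; see also \cite{CJKS20}.
\item For coverings with a non-amenable group, the spectral gap reduces the problem to a local one, and the same conclusion holds; see \cite[Theorem~1.9]{ACDH04}.
\item Baudoin, A.~Chen and L.~Chen \cite{BCC26} treated uniform local trees with a geometric group action whose generators have bounded displacement. Under a condition at small scales, they obtain boundedness for all $p\in[2,\infty)$. Their hypothesis forces the group to be virtually abelian.
\end{itemize}
These results leave open the amenable groups of superpolynomial growth. In a related direction, Mao, Wang and Zhang \cite{MWZ26} showed that for $p>2$ there is no bound that is uniform over all stratified Lie groups. We know of no earlier example of a periodic space whose critical exponent lies strictly between $2$ and $\infty$.

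In this paper, we show that every such exponent occurs. We use the following setting.

\begin{framework}\label{f.main}
Let $G$ be an infinite group with a finite symmetric generating set $S$ and word length $|\cdot|$. A \emph{$G$-periodic space} is a triple $(X,\partial,L)$ of one of the following kinds.
\begin{enumerate}[label=\textup{(F\arabic*)},leftmargin=*]
\item\label{it.F1} $X=G$ with counting measure, $\partial u=\nabla u:=(u(\cdot\,s)-u)_{s\in S}$, and $Lu(x)=\sum_g\mu(g)(u(x)-u(xg))$. The probability measure $\mu$ is \emph{admissible}: it is symmetric, its support generates $G$, and $\sum_g e^{c|g|}\mu(g)<\infty$ for some $c>0$.
\item\label{it.F2} $X$ is a connected Riemannian manifold without boundary, or a connected locally finite metric graph (a cable system), on which $G$ acts freely, properly discontinuously and cocompactly by isometries. Here $\partial$ is the gradient and $L$ is the non-negative Laplacian, with Kirchhoff conditions in the case of a graph.
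\end{enumerate}
\end{framework}

\begin{definition}
Let $p,q\in(1,\infty)$. The \emph{Riesz inequality} $\R{p}$ and the \emph{reverse Riesz inequality} $\RR{q}$ are the estimates
\begin{align}
\norm{\partial L^{-1/2}f}_p&\leq C\norm{f}_p\quad\text{for all }f\in L^p(X)\cap L^2(X),\tag{$\mathrm R_p$}\\
\norm{L^{1/2}u}_q&\leq C\norm{\partial u}_q\quad\text{for all }u\in\Dom(L^{1/2}).\tag{$\mathrm{RR}_q$}
\end{align}
\end{definition}

\begin{theorem}\label{t.main}
For every $p_*\in(2,\infty)$ there is a two-generated solvable group $G$ such that, on every $G$-periodic space,
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item for $p\in[2,\infty)$, the inequality $\R{p}$ holds if and only if $p<p_*$;
\item for $q\in(1,2]$, the inequality $\RR{q}$ holds if and only if $q>p_*/(p_*-1)$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
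\item The critical exponent depends only on $G$. It does not depend on the generating set, on the compact quotient or its dimension, or on the metric.
\item Periodic cable systems are uniform local trees with a geometric action, as in \cite{BCC26}. Our groups have exponential growth, so they do not satisfy the doubling and displacement assumptions made there.
\item The construction does not give finitely presented groups, so it says nothing about universal coverings. Only countably many groups are available there.
\end{enumerate}
\end{remark}

The group has the form $G=N\rtimes\Z$, where $N$ is an increasing union of finite subgroups $N_r$. Let $A_ru$ be the difference between $u$ and its average over the cosets of $N_r$. Put
\begin{equation}\label{e.exponents}
\alpha:=\frac{p_*}{p_*-1}\in(1,2),\qquad\beta:=2-\alpha,\qquad\gamma_p:=\beta+\frac{\alpha}{p}.
\end{equation}
Then $\gamma_p<1+\frac1p$, and $\gamma_p>1$ if and only if $p<p_*$. The central estimate is the following.

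\begin{theorem}\label{t.decay}
Let $\mu$ be admissible on $G$, let $p\in[2,\infty)$, and let $0<\gamma<\gamma_p$. Then
\begin{equation}\tag{$\mathrm D_{p,\gamma}$}
\norm{A_r(1+R^2L)^{-1}}_{p\to p}\leq C(r/R)^{\gamma}\quad\text{for all }r\geq1,\ R>0.
\end{equation}
\end{theorem}

We now describe the proofs and the earlier ideas they use.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $G$ is a permutational wreath product over a lamplighter group. Such products were used to prescribe growth and speed exponents in \cite{BE12,AV17}, and lamps coupled at lacunary distances appear in \cite{BZ21}. Heuristically, a single lamp of $G$ sees a walk on a graph with volume growth $r^\alpha$ and resistance growth $r^\beta$. This resembles the models of \cite{HS09} and suggests the value of $\gamma_p$.
\item The difficulty is that a function on $G$ depends on many lamps at once, and losing a constant factor at each scale would change the exponent. The lamps are arranged in columns, and we treat separately the part of a function that involves one column and the part that involves several. For the second part, a square function argument yields only the square root of a certain failure probability. However, two columns fail independently given the coarse path, and this exactly makes up for the loss.
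\item We pass from one convenient walk to all admissible walks by homogenization and iteration, in the spirit of \cite{AL87}. We then deduce $\R{p}$ from $\D{p,\gamma}$ with $\gamma>1$ by a sharp function argument modelled on \cite{See88}, on sets similar to those of \cite{HeS03}. The failure of $\RR{q}$ is obtained by transference, as in \cite{CW77}.
\end{enumerate}

As an application, Example~\ref{ex.surface} gives, for each $p_*\in(2,\infty)$, a regular covering of the closed orientable surface of genus two such that, for every lifted metric,
\begin{equation}\label{e.ranges}
\R{p}\text{ holds if and only if }1<p<p_*,\qquad\RR{q}\text{ holds if and only if }\tfrac{p_*}{p_*-1}<q<\infty.
\end{equation}

Section~\ref{s.prelim} constructs the group. Section~\ref{s.res} proves Theorem~\ref{t.decay}. Sections~\ref{s.riesz} and~\ref{s.action} prove Theorem~\ref{t.main} in the cases \ref{it.F1} and \ref{it.F2}, respectively. Appendix~\ref{s.app} states the classical inequalities that we use.

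\begin{notation}
An interval means an interval of integers. We write $\norm{\cdot}_{p\to p}$ for the operator norm on $L^p$. The constants $C,c$ may depend on $G$, on the periodic space and on the exponents, but not on scales or functions.
\end{notation}

\section{Preliminaries}\label{s.prelim}

\subsection{The group}
Fix $p_*\in(2,\infty)$. Choose an odd integer $b\geq3$ so large that
\begin{equation}\label{e.K}
K:=b^{p_*-1}\geq48\,b(1+\log b),\qquad\text{and put }k_j:=\lceil K^j\rceil\text{ for }j\geq1.
\end{equation}
Then $b=K^{\alpha-1}$, $K/b=K^\beta$ and $k_j/k_{j+1}\leq2/K$.

Let $\Omega$ be the group of finitely supported functions $\Z\to\Z/b\Z$. Let $H=\Omega\rtimes\langle\sh\rangle$ be the lamplighter group, where $\sh\omega\sh^{-1}=\omega(\cdot-1)$. Let $\Sigma$ be the group of finitely supported sequences $(\sigma_j)_{j\geq1}$ in $\Z/b\Z$, and let $\Sigma_j$ consist of those supported in $\{1,\dots,j\}$. For $\omega\in\Omega$ and $i\in\Z$, put
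\[
\omega[i]:=\bigl(\omega(i+k_j)\bigr)_{j\geq1}\in\Sigma.
\]
We call the points of $\Z\times\Sigma$ \emph{entries}, and we call $\{i\}\times\Sigma$ the $i$-th \emph{column}. The group $H$ acts transitively on entries by
\[
\sh(i,\sigma)=(i+1,\sigma),\qquad\omega(i,\sigma)=(i,\sigma+\omega[i]).
\]

\begin{definition}
Let $M$ be the group of finitely supported functions $\Z\times\Sigma\to\Z/2\Z$. We define $G:=M\rtimes H$ and $N:=M\rtimes\Omega$.
\end{definition}

The group $G$ is solvable. Let $o=(0,0)$, $\mathsf a=\delta_0\in\Omega$ and $\mathsf c=\delta_o\in M$. Then $\sh,\mathsf a,\mathsf c$ generate $G$. Since $\mathsf a$ fixes $o$, the elements $\mathsf a$ and $\mathsf c$ commute. Their orders are coprime, so $G=\langle\sh,\mathsf{ac}\rangle$. We take $S=\{\sh^{\pm1},\mathsf a^{\pm1},\mathsf c\}$; the choice of $S$ does not affect our statements.

For a finite interval $I$, let $\Omega_I$ be the subgroup of $\Omega$ supported in $I$, and put
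\[
W_I:=\{(i,\omega[i]):i\in I,\ \omega\in\Omega_I\},\qquad N_I:=(\Z/2\Z)^{W_I}\rtimes\Omega_I.
\]
The groups $N_I$ are finite, increase with $I$, exhaust $N$, and satisfy $\sh^zN_I\sh^{-z}=N_{I+z}$. We write $\Omega_r,W_r,N_r$ when $I=[-r,r]$, and $W_{r,i}$ for the part of $W_r$ in the $i$-th column. Each $W_{r,i}$ is $\Omega_r$-invariant.

Every $g\in G$ is uniquely of the form $n\sh^z$ with $n\in N$. We call $z(g):=z$ its \emph{height}. Let $\rad(g)$ be the least $r$ with $|z|\leq r$ and $n\in N_r$. Then $\rad(g)\leq|g|$, and
\begin{equation}\label{e.rad}
\rad(g_1\cdots g_n)\leq\max_{l\leq n}\bigl(|z(g_1\cdots g_{l-1})|+|g_l|\bigr).
\end{equation}

\subsection{Averaging operators and resolvents}
We let $G$ act on functions by $(gu)(x)=u(xg)$, and we identify summable measures on $G$ with the corresponding operators. Thus $L=1-\mu$. For a finite subgroup $F$, let $E[F]$ be the uniform measure on $F$; as an operator it is a conditional expectation. For a finite set $W$ of entries, put $E[W]:=E[(\Z/2\Z)^W]$. The operators $E[W]$ commute with each other, and $hE[W]h^{-1}=E[hW]$ for $h\in H$. Define
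\[
A_r:=1-E[N_r],\qquad B_r:=1-E[W_r],\qquad\bar A_r:=1-E[\Omega_r].
\]

\begin{lemma}\label{l.local}
Let $r\leq\rho/2$, and let $g=mh$ with $m\in M$, $h\in H$ and $\rad(g)\leq\rho/2$. Then
\[
A_rg=A_rgA_\rho,\qquad B_rg=B_rgB_\rho,\qquad A_rgE[W_\rho]=\bar A_rhE[W_\rho].
\]
\end{lemma}
\begin{proof}
Write $g=n\sh^z$ and $I=[-\rho,\rho]+z$, so that $N_I$ contains $n$ and $N_r$. Then $gE[N_\rho]=E[N_I]\sh^z$, which $A_r$ annihilates. Also $gE[W_\rho]=nE[W_I]\sh^z$. The other two identities follow because $(\Z/2\Z)^{W_I}$ is normal in $N_I$ with quotient $\Omega_I$.
\end{proof}

Put $\Res_R:=(1+R^2L)^{-1}$. This is the law of the $\mu$-walk at an independent time $\zeta$ with $\Prob(\zeta\geq n)=\theta^n$, where $\theta:=R^2/(1+R^2)$. We have $\norm{L\Res_R}_{p\to p}\leq2R^{-2}$, and
\begin{equation}\label{e.sqrt}
L^{1/2}=\frac2\pi\int_0^\infty(1-\Res_R)\frac{dR}{R^2},
\end{equation}
with convergence in $\ell^1(G)$.

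\begin{lemma}\label{l.tail}
If $\mu$ is admissible, then $\Res_R\{\rad>\rho\}\leq Ce^{-c\rho/R}$ for $R\geq1$, and $\Res_R\{\rad>\rho\}\leq CR^2/\rho^2$ for all $R>0$.
\end{lemma}
\begin{proof}
Let $\rho\geq R\geq1$, and let $Z_n$ be the height of the walk. For small $c$, symmetry gives $\E e^{\pm cZ_1/R}\leq\theta^{-1}$. So $\one_{\{\zeta\geq n\}}e^{\pm cZ_n/R}$ is a supermartingale, and $\Prob(\max_{n\leq\zeta}|Z_n|>\rho/2)\leq2e^{-c\rho/2R}$. A step longer than $\rho/2$ occurs with probability at most $CR^2e^{-c\rho}$. Now \eqref{e.rad} gives the first bound, and hence the second for $R\geq1$. For $R<1$, use $\sum_g\Res_R(g)|g|^2\leq C\E\zeta^2\leq CR^2$.
\end{proof}

\section{Resolvent estimates and their consequences}\label{s.res}

In Sections~\ref{s.cover} and~\ref{s.columns}, the scales $r$ and $\rho$ are positive integers, and we use the model measure
\[
\mu_0:=E[N_0]\,\frac{\sh+\sh^{-1}}2\,E[N_0].
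\]

\subsection{Covering estimates for the model walk}\label{s.cover}
Let $h_n=\omega_n\sh^{Z_n}$ be the projection of the $\mu_0$-walk to $H$. Then $Z_n$ is a simple random walk, and each step resamples $\omega$ uniformly at its two endpoints. At time $n$ the walk \emph{visits} the entry $h_no=(Z_n,\omega_n[Z_n])$. This entry involves only values of $\omega_n$ strictly to the right of $Z_n$. Let $V_n$ be the set of entries visited at times $0,\dots,n$ if $n\geq1$, and let $V_0=\emptyset$. Then $\mu_0^n=\E\bigl[E[V_n]h_n\bigr]$.

Let $T_\rho$ be the first time at which $Z_n=\rho$, and put
\[
\nu_\rho:=\E\bigl[\theta^{T_\rho}E[V_{T_\rho}]h_{T_\rho}\bigr].
\]
By the strong Markov property, $\nu_\rho\nu_{\rho'}=\nu_{\rho+\rho'}$ and
\begin{equation}\label{e.markov}
\Res_R=\Res_R^{(\rho)}+\nu_\rho\Res_R,\qquad\text{hence}\qquad\Res_R=\Res_R^{(r)}+\sum_{l\geq0}\nu_{2^lr}\Res_R^{(2^lr)}.
\end{equation}
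Here $\Res_R^{(\rho)}$ is the contribution of the event $\{\zeta<T_\rho\}$. Its mass is at most $\min(1,2\rho/R)$, because $\E\theta^{T_1}=(1-\sqrt{1-\theta^2})/\theta\geq1-2/R$.

\begin{lemma}\label{l.cover}
Let $j\geq0$, and start the walk from $\omega\sh^i$. With probability at least $\frac12$, it visits every entry of $\{i\}\times(\omega[i]+\Sigma_j)$ before its height reaches $i+k_{j+1}/4$.
\end{lemma}
\begin{proof}
We may take $i=0$. The case $j=0$ is trivial. For $j\geq1$, cut the path into ascents from $0$ to $k_j$ and descents from $k_j$ to $0$. If an ascent starts in the configuration $\omega'$, give it the label $\omega'(k_j)$, and call it successful if it visits all of $\{0\}\times(\omega'[0]+\Sigma_{j-1})$. By induction, each ascent is successful with conditional probability at least $\frac12$. Each label after the first is a fresh uniform sample.

Let $J$ be the number of ascents needed until every label has occurred in a successful ascent. The coupon collector bound gives $\E J\leq1+2b(1+\log b)$. Each descent reaches $k_{j+1}/4$ with conditional probability at most $8/K$. So some descent before the $J$-th ascent does so with probability at most $8\E J/K\leq\frac12$. If none does, the coordinates of $\omega[0]$ beyond the $j$-th have not changed, and all the required entries have been visited.
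\end{proof}

The next lemma is the source of the exponent $\beta$.

\begin{lemma}\label{l.fail}
Let $0<\beta'<\beta$ and $r\leq\rho$. For $|i|\leq r$, let $F_i$ be the event $\{W_{r,i}\not\subset V_{T_\rho}\}$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item There is a random variable $w>0$ such that $\E w\leq C(r/\rho)^{\beta'}$ and
\[
\Prob(F_i\mid w)\leq w,\qquad\Prob(F_i\cap F_{i'}\mid w)\leq w^2\quad\text{for all }i\neq i'.
\]
\item Each entry of $W_r$ is visited within $Cr^2$ steps with probability at least $\frac18$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: ascents.} Let $D\geq4$ be a constant, to be fixed in Step 4. Let $j_0$ be the least index with $k_{j_0}\geq Dr$, and let $d=\lfloor k_{j_0+1}/2\rfloor\leq Cr$. Then $W_{r,i}\subset\{i\}\times\Sigma_{j_0}$. The sites $i+k_j$, with $|i|\leq r$ and $j>j_0$, are distinct and larger than $d$.

Cut the path into ascents from $0$ to $d$ and descents from $d$ to $0$. Let $\ell_i(n)$ be the largest $j>j_0$ such that $\omega(i+k_j)\neq0$ at the start of the $n$-th ascent, or $j_0$ if there is none. If $\ell_i(n)=j_0$, this ascent visits all of $W_{r,i}$ with conditional probability at least $\frac14$. Indeed, it reaches $i$ with probability at least $\frac12$, and Lemma~\ref{l.cover} then applies. Since $\ell_i(1)=j_0$ and $\Prob(T_d>Cr^2)\leq\frac18$ for large $C$, we obtain (2).

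\emph{Step 2: independence.} If $\rho<2k_{j_0+1}$, take $w=1$. Otherwise, let $Y_n$ be the maximal height of the $n$-th descent. The $Y_n$ are independent, with $\Prob(Y_n\geq y)=d/y$ for integers $y\geq d$. Let $n_*$ be the first $n$ with $Y_n\geq\rho$, and put
\[
v_i:=\#\{n\leq n_*:\ell_i(n)=j_0\},\qquad\kappa:=\sqrt{3/4}.
\]
The variables $n_*$ and $\ell_i(n)$ depend only on the steps and samples of the descents, and those of the ascents are independent of them. Given the descents, Step 1 bounds the probability of $F_i$ by $\kappa^{2v_i}$. Hence it bounds that of $F_i\cap F_{i'}$ by $\kappa^{v_i}\kappa^{v_{i'}}$. Given $Y=(Y_n)$, the variables $v_i$ are independent, since they involve disjoint sets of sites. It therefore suffices to find a function $w$ of $Y$, with the stated mean, such that $\E[\kappa^{v_i}\mid Y]\leq w$ for every $i$.

\emph{Step 3: a dominating chain.} Call $Y_n$ \emph{clear of order $J\geq j_0$} if $k_J+r\leq Y_n<k_{J+1}-r$. Call it \emph{doubtful of order $J>j_0$} if $k_J-r\leq Y_n<k_J+r$. Let $\xi_n$ be independent variables with $\Prob(\xi_n\geq l)=b^{-l}$ for integers $l\geq0$. Define $\ell(1)=j_0$ and, when $Y_n$ has order $J$,
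\[
\ell(n+1):=\begin{cases}
\max(j_0,J-\xi_n)&\text{if $Y_n$ is clear and }\ell(n)\leq J,\\
\max(\ell(n),J)&\text{otherwise.}
\end{cases}
\]
This rule is non-decreasing in $\ell(n)$. At a clear step, $\ell_i$ obeys the same rule in law. At a doubtful step, $\ell_i(n+1)\leq\max(\ell_i(n),J)$. So, given $Y$, we can couple the two chains so that $\ell_i\leq\ell$. We may thus take
\[
w:=\E[\kappa^v\mid Y],\qquad v:=\#\{n\leq n_*:\ell(n)=j_0\}.
\]

\emph{Step 4: a supermartingale.} Put $\Lambda=K^{\beta'}\in(1,K/b)$. Let $\varphi(j_0)=0$, and let $\varphi(j)=\Lambda^{j-j_0}$ for $j>j_0$. For $J>j_0$, the probability of being clear of order $J$ is $dK^{-J}(1-K^{-1}+O(D^{-1}))$, and that of being doubtful of order $J$ is $dK^{-J}O(D^{-1})$. Also $\E\Lambda^{-\xi_n}=(1-b^{-1})/(1-(b\Lambda)^{-1})$. Summing over $J\geq j$, we find for $j>j_0$ that
\begin{multline*}
\E[\varphi(\ell(n+1))\mid\ell(n)=j]-\varphi(j)\\
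\leq dK^{-j}\varphi(j)\left(\frac{(1-K^{-1})(1-b^{-1})}{(1-\Lambda K^{-1})(1-(b\Lambda)^{-1})}-1+O(D^{-1})\right).
\end{multline*}
The denominator exceeds the numerator by $(\Lambda-1)((b\Lambda)^{-1}-K^{-1})>0$. Fix $D$ so large that the right-hand side is negative. The same summation gives $\E[\varphi(\ell(n+1))\mid\ell(n)=j_0]\leq C_1$. If $A$ is defined by $\kappa(A+C_1)=A$, it follows that
\[
\kappa^{\#\{m<n\,:\,\ell(m)=j_0\}}\bigl(A+\varphi(\ell(n))\bigr)
\]
is a non-negative supermartingale starting from $A$.

Let $J_*>j_0$ be the largest index with $k_{J_*}+r\leq\rho$. The order of $Y_{n_*}$ is at least $J_*$. Hence $\ell(n_*+1)\geq J_*$ whenever $\xi_{n_*}=0$. This event is independent of $v$ and has probability at least $\frac12$. Stopping at $n_*+1$ gives $\E w=\E\kappa^v\leq2A\Lambda^{j_0-J_*}\leq C(r/\rho)^{\beta'}$.
\end{proof}

\subsection{One column and several columns}\label{s.columns}
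For $|i|\leq r$, put $e_i=E[W_{r,i}]$. The operator $\mathcal N_r:=\sum_i(1-e_i)$ has integer spectrum. Let $B_r'$ and $B_r''$ be its spectral projections for $\{1\}$ and $\{2,3,\dots\}$. Then
\[
B_r=B_r'+B_r'',\qquad B_r'=\sum_iP_{r,i},\quad\text{where }P_{r,i}:=(1-e_i)\prod_{i'\neq i}e_{i'}.
\]
If $\rad(g)\leq r$, then conjugation by $g^{-1}$ maps each $W_{r,i}$ into $W_{2r,i-z(g)}$. Hence $g^{-1}\mathcal N_rg\leq\mathcal N_{2r}$, and since these operators commute,
\begin{equation}\label{e.twolocal}
B_r''g=B_r''gB_{2r}''.
\end{equation}
For $U\subset[-r,r]$, write $e_U=\prod_{i\in U}e_i$ and $U^c=[-r,r]\setminus U$. The argument for the next lemma goes back to \cite{Bou80,Pis82}.

\begin{lemma}\label{l.proj}
Let $1<p<\infty$. The operators $B_r'$ and $B_r''$ are bounded on $\ell^p(G)$ uniformly in $r$, and
\[
\norm{B_r''u}_p\leq C\max_U\norm{(1-e_U)(1-e_{U^c})u}_p.
\]
\end{lemma}
\begin{proof}
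The operator $\mathcal N_r$ generates a symmetric Markov semigroup. By Lemma~\ref{l.semi}(1), the operator-valued polynomial $x\mapsto x^{\mathcal N_r}$ has norm at most $1$ on $[0,1]$ and on a disc $|x|\leq c_p$. Cauchy's estimates bound $B_r'$ and $B_r''$, and give $\norm{x^{\mathcal N_r}B_r''}_{p\to p}\leq Cx^2$ for $x\in[0,1]$.

The average of $(1-e_U)(1-e_{U^c})$ over all $U$ is $(1-2^{1-\mathcal N_r})B_r''$. Multiplying it by the uniformly bounded operator $\sum_{l\geq0}2^l\,2^{-l\mathcal N_r}B_r''$ gives $B_r''$.
\end{proof}

\begin{lemma}\label{l.two}
Let $2\leq p<\infty$ and $0<\beta'<\beta$. Then $\norm{B_r''\Res_R}_{p\to p}\leq C(r/R)^{\beta'}$.
\end{lemma}
\begin{proof}
By \eqref{e.markov} and $\beta'<1$, it suffices to prove $\norm{B_r''\nu_\rho}_{p\to p}\leq C(r/\rho)^{\beta'}$ for $\rho\geq r$. Fix $U$. For $i\in U$, let $d_i=(1-e_i)\prod_{i'\in U,\,i'<i}e_{i'}$, and define $d_i$ in the same way for $i\in U^c$. These are two commuting families of martingale differences. Lemma~\ref{l.mart}(1) and Khintchine's inequality give
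\[
\norm{(1-e_U)(1-e_{U^c})u}_p^2\asymp\Bigl\lVert\sum_{i\in U,\,i'\in U^c}|d_id_{i'}u|^2\Bigr\rVert_{p/2}.
\]
Write $V=V_{T_\rho}$ and $h=h_{T_\rho}$. The operator $d_id_{i'}E[V]$ vanishes outside $F_i\cap F_{i'}$. With $w$ as in Lemma~\ref{l.fail}, the Cauchy--Schwarz inequality gives the pointwise bound
\[
|d_id_{i'}\nu_\rho f|^2\leq\E\bigl[w^{-1}\one_{F_i\cap F_{i'}}\bigr]\;\E\bigl[w\,E[V]|d_id_{i'}hf|^2\bigr].
\]
The first factor is at most $\E w$. Sum over $i,i'$ and take the norm in $\ell^{p/2}$. Since $E[V]$ and $h$ are contractions, we get
\[
\norm{(1-e_U)(1-e_{U^c})\nu_\rho f}_p^2\leq C(\E w)^2\norm f_p^2.
\]
Lemmas~\ref{l.proj} and~\ref{l.fail} complete the proof.
\end{proof}

Let $\rho_l=2^l\rho$. Let $\mathcal A_l$ be the event that $l\geq0$ is the least integer with $\min_{n\leq T_\rho}Z_n\geq-\rho_l$. Write $\nu_\rho=\sum_l\nu_{\rho,l}$ accordingly. The measure $\nu_{\rho,l}$ has mass at most $2^{1-l}$ and is supported in $\{\rad\leq\rho_l\}$.

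\begin{lemma}\label{l.one}
Let $2\leq p<\infty$, $0<\beta'<\beta$ and $r\leq\rho$. Then
\[
\norm{B_rB_{\rho_l}'\nu_{\rho,l}}_{p\to p}\leq C2^{-l}(r/\rho)^{\beta'}.
\]
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{e.joint}
\varepsilon:=\max_{|i|\leq r}\Prob(F_i\cap\mathcal A_l)\leq C2^{-l}(r/\rho)^{\beta'}.
\end{equation}
For $l=0$ this is Lemma~\ref{l.fail}. Let $l\geq1$ and $y=\rho_{l-1}$. On $\mathcal A_l$, either $T_{-y}<T_r$, or $T_{2^kr}<T_{-y}<T_{2^{k+1}r}$ for some $k\geq0$ with $2^kr<\rho$. The first event has probability at most $r/y$. By Lemma~\ref{l.fail} and the Markov property at $T_{2^kr}$, the intersection of the second with $F_i$ has probability at most $C2^{-k\beta'}2^kr/y$. Summing over $k$ gives \eqref{e.joint}.

Now condition on the path $(Z_n)_{n\leq T_\rho}$, and let $I$ be its range. After the last resampling of a site $x\in I$, the walk never goes to the left of $x$. So no visited entry involves the final value of $\omega(x)$. Hence $\omega_{T_\rho}$ is uniform on $\Omega_I$ and conditionally independent of $V=V_{T_\rho}$, and
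\[
\nu_{\rho,l}=\E\bigl[\theta^{T_\rho}\one_{\mathcal A_l}E[V]E[\Omega_I]\bigr]\sh^\rho.
\]
Put $P_i=P_{\rho_l,i}$. On $\mathcal A_l$ we have $V\subset W_{\rho_l}$, and $P_i$ commutes with $E[\Omega_I]$. The other columns of $W_{\rho_l}$ act trivially on the range of $P_i$, so
\[
B_rE[V]P_i=(1-E[W_{r,i}])\,E[V\cap W_{\rho_l,i}]\,P_i.
\]
This vanishes unless $|i|\leq r$ and $F_i$ occurs. Thus $B_rP_i\nu_{\rho,l}\sh^{-\rho}$ is a linear combination of operators $mE[\Omega_I]P_i$, where $m\in M$ is supported in $W_{\rho_l,i}$ and $I$ has right endpoint $\rho$. The absolute values of the coefficients add up to at most $2\varepsilon$.

By convexity, it remains to bound $\sum_i\pm m_iE[\Omega_{I_i}]P_i$, uniformly in the signs and in the choices of $m_i$ and $I_i$. This operator equals $(\prod_im_i)\sum_i\pm P_iE[\Omega_{I_i}]$. Functions in the ranges of the $P_i$ form martingale differences, and the intervals $I_i$ are nested. Lemmas~\ref{l.mart} and~\ref{l.proj} therefore give
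\begin{align*}
\Bigl\lVert\sum_i\pm P_iE[\Omega_{I_i}]f\Bigr\rVert_p&\leq C\Bigl\lVert\Bigl(\sum_i|E[\Omega_{I_i}]P_if|^2\Bigr)^{1/2}\Bigr\rVert_p\\
&\leq C\Bigl\lVert\Bigl(\sum_i|P_if|^2\Bigr)^{1/2}\Bigr\rVert_p\leq C\norm{B_{\rho_l}'f}_p\leq C\norm f_p.\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{p.B}
Let $2\leq p<\infty$ and $0<\gamma<\gamma_p$. Let $\bar\Res_R$ be the projection of $\Res_R$ to the subgroup $H$. Then
\[
\norm{B_r\Res_R}_{p\to p}\leq C(r/R)^\gamma,\qquad\norm{\bar A_r\bar\Res_R}_{p\to p}\leq C(r/R)^{1+1/p}.
\]
\end{proposition}
\begin{proof}
\emph{Step 1: every exponent below $\beta$, for every $p$.} Let $0<\beta''<\beta'<\beta$, and let $u=\Res_Rf$ with $\norm f_p\leq1$. For $\rho\geq r$ we have $B_r=B_r(B_{\rho_l}'+B_{\rho_l}'')$. By \eqref{e.markov}, Lemma~\ref{l.local} and \eqref{e.twolocal},
\[
B_ru=B_r\Res_R^{(\rho)}f+\sum_{l\geq0}B_rB_{\rho_l}'\nu_{\rho,l}B_{2\rho_l}u+\sum_{l\geq0}B_rB_{\rho_l}''\nu_{\rho,l}B_{2\rho_l}''u.
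\]
Lemmas~\ref{l.one} and~\ref{l.two} give
\[
\norm{B_ru}_p\leq C\frac\rho R+C\Bigl(\frac r\rho\Bigr)^{\beta'}\sum_{l\geq0}2^{-l}\norm{B_{2\rho_l}u}_p+C\Bigl(\frac\rho R\Bigr)^{\beta'}.
\]
Let $\Theta=\sup_{r\geq1}(R/r)^{\beta''}\norm{B_ru}_p$, which is finite. The terms with $r\geq R$ are at most $2$. For $r\leq R$, take $\rho=\lambda r$ with an integer $\lambda$. We get $\Theta\leq C\lambda^{\beta''-\beta'}\Theta+C\lambda$. Fixing a large $\lambda$ gives $\norm{B_r\Res_R}_{p\to p}\leq C(r/R)^{\beta''}$.

\emph{Step 2: the case $p=2$.} Write points of $G$ as $mh$ and take the Fourier transform in $m$. Characters of $M$ correspond to sets $\Xi$ of entries. For fixed $\Xi$, the operator $\Res_R$ acts on $\ell^2(H)$ by the symmetric kernel
\[
k(h,h')=\Prob(hh_\zeta=h',\ hV_\zeta\cap\Xi=\emptyset),
\]
and $B_r$ acts as multiplication by the indicator of
\begin{equation}\label{e.U}
U_r:=\{h\in H:hW_r\cap\Xi\neq\emptyset\}.
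\end{equation}
If $h\in U_r$, then $\sum_{h'}k(h,h')$ is at most the probability that a given entry of $W_r$ is not visited by time $\zeta$. By Lemma~\ref{l.fail}(1) and the decomposition in \eqref{e.markov}, this is at most $C(r/R)^{\beta'}$.

By symmetry, $\sum_{h\in U_r}k(h,h')$ is at most $1-\theta$ times the expected time that the walk from $h'$ spends in $U_r$ before being killed on $\Xi$. By Lemma~\ref{l.fail}(2), this expected time is at most $Cr^2$. Schur's test gives $\norm{B_r\Res_R}_{2\to2}\leq C(r/R)^{1+\beta'/2}$.

Now interpolate between this bound and Step 1 at a large exponent $p_0$. As $p_0\to\infty$ and $\beta'',\beta'\to\beta$, the resulting exponent tends to $\frac2p(1+\frac\beta2)+(1-\frac2p)\beta=\gamma_p$.

\emph{Step 3: the group $H$.} Paths whose range contains $[-r,r]$ contribute nothing to $\bar A_r\bar\Res_R$. Hence $\norm{\bar A_r\bar\Res_R}_{\infty\to\infty}\leq Cr/R$. On $\ell^2(H)$, take the Fourier transform in $\omega$. Then $\bar\Res_R$ becomes the resolvent of simple random walk killed on a subset of $\Z$, and $\bar A_r$ becomes the indicator of the $r$-neighbourhood of that subset. The two sums in Schur's test are at most $Cr/R$ and $Cr^2/R^2$, so $\norm{\bar A_r\bar\Res_R}_{2\to2}\leq C(r/R)^{3/2}$. Interpolate, and sum over the cosets of $H$ in $G$.
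\end{proof}

Taking integer parts, we see that Proposition~\ref{p.B} holds for all real $r\geq1$.

\subsection{General admissible measures}

\begin{lemma}\label{l.iter}
Let $\mu$ be admissible, $2\leq p<\infty$ and $0<\gamma<\gamma'\leq2$. For $\lambda\geq3$ and $r\geq1$, put $\rho=r\lambda\log^2\lambda$. Suppose that there is a constant $C_0$, and for every $\lambda$ there are constants $r_\lambda\geq1$ and $C_\lambda$, such that
\begin{equation}\label{e.onestep}
\norm{A_r\Res_{\lambda r}A_\rho u}_p\leq C_0\lambda^{-\gamma'}\norm{A_\rho u}_p+C_\lambda(r/R)^\gamma
\end{equation}
whenever $r_\lambda\leq r\leq R$, $u=\Res_Rf$ and $\norm f_p\leq1$. Then $\D{p,\gamma}$ holds.
\end{lemma}
\begin{proof}
We have $u=\Res_{\lambda r}u+\lambda^2r^2\Res_{\lambda r}Lu$. Since $N$ is infinite, we also have $u=A_\rho u+\sum_{l\geq0}E[N_{2^l\rho}]A_{2^{l+1}\rho}u$ in $\ell^p$. By Lemmas~\ref{l.local} and~\ref{l.tail},
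\[
\norm{A_r\Res_{\lambda r}E[N_{2^l\rho}]}_{p\to p}\leq C\exp(-c2^l\log^2\lambda).
\]
Hence the finite quantity $\Theta=\sup_{r\geq r_\lambda}(R/r)^\gamma\norm{A_ru}_p$ satisfies
\[
\Theta\leq(\lambda\log^2\lambda)^\gamma\Bigl(C_0\lambda^{-\gamma'}+C\sum_{l\geq0}2^{l\gamma}e^{-c2^l\log^2\lambda}\Bigr)\Theta+C_\lambda'.
\]
Fix $\lambda$ so large that the coefficient of $\Theta$ is at most $\frac12$. For $r<r_\lambda$, use $A_r=A_rA_{r_\lambda}$.
\end{proof}

\begin{lemma}\label{l.model}
Theorem~\ref{t.decay} holds for $\mu_0$.
\end{lemma}
\begin{proof}
Write $A_\rho=E[W_\rho]A_\rho+B_\rho$. Lemmas~\ref{l.local} and~\ref{l.tail} and Proposition~\ref{p.B} give
\[
\norm{A_r\Res_{\lambda r}E[W_\rho]}_{p\to p}\leq\norm{\bar A_r\bar\Res_{\lambda r}}_{p\to p}+Ce^{-c\log^2\lambda}\leq C\lambda^{-1-1/p},
\]
and $\norm{B_\rho u}_p\leq C(\rho/R)^\gamma$. Thus \eqref{e.onestep} holds with $\gamma'=1+\frac1p>\gamma_p$.
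\end{proof}

\begin{lemma}\label{l.second}
Suppose that an admissible $\mu$ satisfies $\D{p,\gamma}$ with $0<\gamma\leq2$. Then
\[
\norm{(\sh^y-1)^2\Res_R}_{p\to p}\leq C(y/R)^\gamma\quad\text{for all integers }y\geq1.
\]
\end{lemma}
\begin{proof}
We may assume $y\leq R$. Let $u=\Res_Rf$ with $\norm f_p\leq1$, and let $\bar L=\sum_g\mu(g)(1-\sh^{z(g)})$. The symbol of $\bar L$ is analytic on the circle, and its only zero is a double zero at $1$. So $(\sh-1)^2/\bar L$ has exponentially decaying coefficients. It follows that $(\sh^y-1)^2=\sum_{v\in\Z}k(v)\sh^v\bar L$, where
\[
\sum_v|k(v)|\leq Cy^2,\qquad\sum_{|v|>3y}|k(v)|\leq Cy^2e^{-cy}.
\]
By Lemma~\ref{l.local}, $\norm{A_{4y}(\sh^y-1)^2u}_p\leq C\norm{A_{8y}u}_p\leq C(y/R)^\gamma$. The remaining part is
\[
E[N_{4y}](\sh^y-1)^2u=\sum_vk(v)E[N_{4y}]\sh^v\Bigl(Lu+\sum_g\mu(g)(g-\sh^{z(g)})u\Bigr).
\]
The terms with $Lu$ contribute at most $Cy^2/R^2$. The other terms vanish when $|v|+|g|\leq4y$. Moreover, $\norm{(g-\sh^{z(g)})u}_p\leq2\norm{A_{2|g|}u}_p\leq C(|g|/R)^\gamma$ for $g\neq e$. So they contribute at most $Cy^2e^{-cy}R^{-\gamma}$.
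\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.decay}]
Let $\mu$ be admissible and put $\varsigma^2=\sum_g\mu(g)z(g)^2>0$. Write $L_0$ and $\Res_R^0$ for the operators associated with $\mu_0$. We claim that
\begin{equation}\label{e.homog}
\lim_{R\to\infty}\norm{\Res_R-\Res^0_{\varsigma R}}_{p\to p}=0.
\end{equation}
By interpolation with $\ell^\infty$, it suffices to treat $p=2$. Let $u=\Res^0_{\varsigma R}f$ and $v=\Res_Rf'$, where $f,f'$ are unit vectors. Then
\begin{equation}\label{e.residentity}
\langle(\Res_R-\Res^0_{\varsigma R})f,f'\rangle=R^2\langle(\varsigma^2L_0-L)u,v\rangle.
\end{equation}
Fix $\tau\in(1,\gamma_2)$ and $g\neq e$, and write $z=z(g)$. Since $\langle Lv,v\rangle\leq R^{-2}$, we have $\norm{(g-1)v}_2\leq C|g|/R$. Lemmas~\ref{l.local} and~\ref{l.model} give $\norm{A_{|g|}(g-1)u}_2\leq C(|g|/R)^\tau$. The same bounds hold with $\sh^z-1$ in place of $g-1$, and $E[N_{|g|}]g=E[N_{|g|}]\sh^z$. Therefore
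\begin{align*}
\langle(g-1)u,(g-1)v\rangle&=\langle(\sh^z-1)u,(\sh^z-1)v\rangle+O(|g|^3R^{-1-\tau})\\
&=z^2\langle(\sh-1)u,(\sh-1)v\rangle+O(|g|^3R^{-1-\tau}).
\end{align*}
The second line uses $\norm{(\sh-1)^2u}_2\leq CR^{-\tau}$, from Lemma~\ref{l.second}. Summing against $\frac12(\varsigma^2\mu_0-\mu)$ cancels the main terms. Hence \eqref{e.residentity} is $O(R^{1-\tau})$, which proves \eqref{e.homog}.

Let $\gamma<\gamma'<\gamma_p$. By \eqref{e.homog} and Lemma~\ref{l.model}, there is $C_0$ such that, for each $\lambda$ and all sufficiently large $r$, we have $\norm{A_r\Res_{\lambda r}}_{p\to p}\leq C_0\lambda^{-\gamma'}$. Now apply Lemma~\ref{l.iter}.
\end{proof}

\section{Boundedness of the Riesz transform}\label{s.riesz}
In this section $\mu$ is any admissible measure on $G$, and functions are real-valued.

\subsection{Estimates below the critical exponent}

\begin{proposition}\label{p.riesz}
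Let $2<p<p_*$. Then $\norm{\nabla u}_p\leq C\norm{L^{1/2}u}_p$ for all $u\in\ell^p(G)$.
\end{proposition}
\begin{proof}
By density, assume that $u$ is finitely supported, and put $f=L^{1/2}u$. Fix $\gamma\in(1,\gamma_p)$.

\emph{Step 1: a Besov estimate.} Define
\[
\ex(u,r):=\norm{A_ru}_p+\max_{1\leq y\leq r}\norm{(\sh^y-1)^2u}_p,\qquad\epsilon_j:=2^{-j}\ex(u,2^{j+4}).
\]
We have $u=c\int_0^\infty f_R\,dR$, where $f_R=R^2Le^{-R^2L}f$. Let $a(R)=\norm{f_R}_p+\norm{R^2Lf_R}_p$. Theorem~\ref{t.decay} and Lemma~\ref{l.second} give $\ex(f_R,r)\leq C\min(1,r/R)^\gamma a(R)$, so
\[
\frac{\ex(u,r)}r\leq C\int_0^\infty\min\Bigl(\frac Rr,\Bigl(\frac rR\Bigr)^{\gamma-1}\Bigr)a(R)\frac{dR}R.
\]
Since $\gamma>1$, Schur's test and Lemma~\ref{l.semi}(2) yield
\begin{equation}\label{e.besov}
\sum_{j\geq0}\epsilon_j^p\leq C\norm f_p^p.
\end{equation}
In particular, $\norm{(s-1)u}_p\leq2\norm{A_1u}_p\leq C\norm f_p$ for $s\in\{\mathsf a^{\pm1},\mathsf c\}$. It remains to estimate $F:=(\sh-1)u$.

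\emph{Step 2: affine approximation.} Identify $n\sh^z$ with $(n,z)$. Let $I$ be a dyadic interval with $\ell=2^j$ points, and let $kI$ be its concentric dilate for odd $k$. The \emph{cells of generation $j$} are the sets $Q=nN_{9I}\times I$, and we put $kQ=nN_{9I}\times kI$. The cells form nested partitions of $G$. Let $\E_j$ be the corresponding averaging operators.

We claim that there are affine functions $\varphi_Q$ of the height such that
\begin{equation}\label{e.affine}
\sum_{Q\text{ of generation }j}\norm{u-\varphi_Q}_{\ell^p(5Q)}^p\leq C(\ell\epsilon_j)^p.
\end{equation}
Put $\tilde u=\ell^{-2}\sum_{0\leq y,y'<\ell}\sh^{y-y'}u$. This kernel is symmetric, so $\norm{u-\tilde u}_p\leq\ex(u,\ell)$. Also $\ell^2\norm{(\sh-1)^2\tilde u}_p=\norm{(\sh^\ell-1)^2u}_p$. By Taylor's formula, each $\tilde u(n',\cdot)$ is within $C\ell^2\norm{(\sh-1)^2\tilde u(n',\cdot)}_{\ell^p(5I)}$ of an affine function in $\ell^p(5I)$. Let $\varphi_Q$ be the average of these affine functions over $n'\in nN_{9I}$. This proves \eqref{e.affine} with $u$ replaced by its average over the coset. That replacement costs at most $C\norm{A_{8\ell}u}_p^p$, because $9I\subset[z-8\ell,z+8\ell]$ for $z\in5I$. The claim follows.

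Let $F_j$ be equal to the slope of $\varphi_Q$ on each cell $Q$ of generation $j$. If $\hat Q$ is the parent of $Q$, then $5Q\subset5\hat Q$. Hence \eqref{e.affine} gives
\begin{equation}\label{e.slopes}
\norm{F_j-F_{j+1}}_p\leq C(\epsilon_j+\epsilon_{j+1}),\qquad\norm{F-F_j}_p\leq C2^j\epsilon_j.
\end{equation}

\emph{Step 3: a Caccioppoli inequality.} Fix $p_1\in(2,p)$. Put
\[
f^*=\sup_{R>0}\bigl(\Res_R|f|^{p_1}\bigr)^{1/p_1},\qquad L_\ell=\sum_{|g|\leq\ell}\mu(g)(1-g),\qquad\eta_j=\ell\,|(L-L_\ell)u|.
\]
Then $|f|\leq f^*$, $\norm{f^*}_p\leq C\norm f_p$ by Lemma~\ref{l.semi}(2), and $\norm{\eta_j}_p\leq Ce^{-c\ell}\norm{\nabla u}_p$. We show that, for all large $j$ and all cells $Q$ of generation $j$,
\begin{equation}\label{e.cacc}
\sum_Q|F-F_j|^2\leq C\sum_{5Q}\bigl(\ell^{-2}|u-\varphi_Q|^2+\eta_j^2+(f^*)^2\bigr).
\end{equation}

Let $v=u-\varphi_Q$. Let $\chi$ be the indicator of $nN_{9I}$ times a $[0,1]$-valued, $C/\ell$-Lipschitz function of the height, equal to $1$ on $I\cup(I+1)$ and supported in $3I$. If $x\in3Q$ and $\rad(g)\leq\ell$, then $xg\in5Q$. So $|\chi(xg)-\chi(x)|\leq C|g|/\ell$ whenever $|g|\leq\ell$. For large $j$, the elements of the support of $\mu$ with $|g|\leq\ell$ include a fixed generating set. Hence
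\begin{align*}
c\norm{\nabla(\chi v)}_2^2&\leq\langle L_\ell(\chi v),\chi v\rangle\\
&=\langle L_\ell v,\chi^2v\rangle+\frac12\sum_{x}\sum_{|g|\leq\ell}\mu(g)v(x)v(xg)\bigl(\chi(xg)-\chi(x)\bigr)^2.
\end{align*}
The last sum is at most $C\ell^{-2}\norm v_{\ell^2(5Q)}^2$. By symmetry $L_\ell\varphi_Q=0$, so
\[
L_\ell v=L^{1/2}(f\one_{5Q})+L^{1/2}(f\one_{G\setminus5Q})-(L-L_\ell)u.
\]
The pairing of the first term with $\chi^2v$ is at most
\[
C\norm f_{\ell^2(5Q)}\norm{\nabla(\chi^2v)}_2\leq C\norm f_{\ell^2(5Q)}\bigl(\norm{\nabla(\chi v)}_2+\ell^{-1}\norm v_{\ell^2(5Q)}\bigr).
\]
On $3Q$, formula \eqref{e.sqrt}, H\"older's inequality and Lemma~\ref{l.tail} bound the second term by
\[
Cf^*\int_0^\infty\min(1,R/\ell)^{2-2/p_1}\frac{dR}{R^2}\leq C\ell^{-1}f^*.
\]
The third term has modulus $\ell^{-1}\eta_j$. Young's inequality now gives \eqref{e.cacc}.

\emph{Step 4: conclusion.} The maximal operator $\mathcal M\psi(x)=\sup_{Q\ni x}|5Q|^{-1}\sum_{5Q}|\psi|$ is bounded on $\ell^{p/2}(G)$. Indeed, for fixed $z$ there are five intervals $I$ of each generation with $z\in5I$, and the intervals $9I$ are nested when their generations differ by at least two. So they split into ten chains. Apply Doob's inequality in the variable $n$ and the Hardy--Littlewood inequality in the variable $z$.

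Put $\Gamma_j=(\E_j|F-F_j|^2)^{1/2}$, and let $j_1$ be large. For the first two terms of \eqref{e.cacc}, bound the supremum over $j$ by the $\ell^p$-sum and use \eqref{e.affine} and \eqref{e.besov}. For the third, use $\mathcal M$. This gives
\[
\Bigl\lVert\sup_{j\geq j_1}\Gamma_j\Bigr\rVert_p\leq C\norm f_p+Ce^{-c2^{j_1}}\norm{\nabla u}_p,
\]
with $C$ independent of $j_1$. Moreover,
\[
(\E_j|F-\E_{j+1}F|^2)^{1/2}\leq\Gamma_j+|F_j-F_{j+1}|+\Gamma_{j+1},\qquad\norm{F-\E_{j_1}F}_p\leq2\norm{F-F_{j_1}}_p.
\]
Apply Lemma~\ref{l.mart}(3) to the sequence $1,\E_{j_1},\E_{j_1+1},\dots$. Using \eqref{e.slopes} and Step 1, we obtain
\[
\norm{\nabla u}_p\leq C2^{j_1}\norm f_p+Ce^{-c2^{j_1}}\norm{\nabla u}_p.
\]
For a large fixed $j_1$, the last term is absorbed.
\end{proof}

\subsection{Reverse Riesz inequality}

\begin{proposition}\label{p.reverse}
If $1<q\leq\alpha$, there is no constant $C$ such that $\norm{L^{1/2}u}_q\leq C\norm{\nabla u}_q$ for all finitely supported $u$.
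\end{proposition}
\begin{proof}
Let $\Mean$ be a limit, along a free ultrafilter, of the averages over the right F\o lner sets $\Phi_k=N_k\times[-k,k]$. For bounded $f$, put $\norm f_{q,\Mean}=(\Mean|f|^q)^{1/q}$. For every $T\in\ell^1(G)$, we have
\[
\norm{T(f\one_{\Phi_k})-\one_{\Phi_k}Tf}_q=o(|\Phi_k|^{1/q}).
\]
So inequalities between $\ell^q$-norms of such convolutions transfer to $\norm{\cdot}_{q,\Mean}$. It suffices to violate the inequality for this seminorm.

Fix $n\geq1$, and put
\[
\Xi=\{(i,\sigma):i\in k_n\Z,\ \sigma_1=\dots=\sigma_n=0\},\qquad f(mh)=\prod_{x\in\Xi}(-1)^{m(x)},\qquad\delta=\frac1{k_nb^n}.
\]
Regard the sets $U_r$ of \eqref{e.U} as subsets of $G$. The space of functions $f(mh)\psi(h)$ is invariant under $G$, and $B_r$ acts on it as multiplication by $\one_{U_r}$.

A point $m\omega\sh^z$ lies in $U_r$ if and only if there is $i\in k_n\Z$ with $|i-z|\leq r$ such that $\omega(i+k_j)=0$ for all $j\leq n$ with $i+k_j>z+r$. These constraints include all $j\leq n$ with $k_j>2r$. If $r=k_j$ and $z-k_j<i\leq z$, they include only indices larger than $j$. Since $b=K^{\alpha-1}$, it follows that
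\begin{equation}\label{e.density}
\Mean(U_r)\leq C\delta r^\alpha\quad(r\geq1),\qquad\Mean(U_{k_j})\geq c\,\delta k_j^\alpha\quad(1\leq j\leq n).
\end{equation}
The function $f$ is fixed by $\sh$ and $\mathsf a$, and $\mathsf cf=f$ outside $U_0$. Hence $\norm{\nabla f}_{q,\Mean}^q\leq C\delta$.

Let $r=k_j$ with $j\leq n$, let $R\in[\lambda r,2\lambda r]$, and let $\rho=r\lambda\log^2\lambda$. Split $f=B_\rho f+(1-B_\rho)f$. For the first part, Theorem~\ref{t.decay} gives $\norm{B_r\Res_R}_{2\to2}\leq C/\lambda$. For the second, Lemmas~\ref{l.local} and~\ref{l.tail} give $|B_r\Res_R(1-B_\rho)f|\leq Ce^{-c\log^2\lambda}\one_{U_r}$. By \eqref{e.density},
\[
\norm{\one_{U_r}\Res_Rf}_{2,\Mean}\leq C\bigl(\lambda^{-1}(\lambda\log^2\lambda)^{\alpha/2}+e^{-c\log^2\lambda}\bigr)\Mean(U_r)^{1/2}\leq\tfrac12\Mean(U_r)^{1/2},
\]
where we use $\alpha<2$ to fix a large $\lambda$, independent of $j$ and $n$.

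Since $|f|=1$, we have $1-f\Res_Rf\geq0$ everywhere. By \eqref{e.sqrt},
\[
|L^{1/2}f|\geq\sum_{j=1}^n\psi_j,\qquad\psi_j:=\frac2\pi\int_{\lambda k_j}^{2\lambda k_j}(1-f\Res_Rf)\frac{dR}{R^2}\geq0.
\]
The preceding estimate gives $\Mean(\one_{U_{k_j}}\psi_j)\geq c\,k_j^{-1}\Mean(U_{k_j})$. By H\"older's inequality and \eqref{e.density},
\[
\norm{L^{1/2}f}_{q,\Mean}^q\geq\sum_{j=1}^n\Mean(\psi_j^q)\geq c\,\delta\sum_{j=1}^nk_j^{\alpha-q}\geq c\,n\,\norm{\nabla f}_{q,\Mean}^q.
\]
Letting $n\to\infty$ completes the proof.
\end{proof}

\section{Geometric group actions}\label{s.action}

\subsection{Discretization of manifolds and cable systems}
Let $X$ be as in \ref{it.F2}. We now write $L_X$ for its Laplacian and $L_\mu=1-\mu$ for operators on $G$. Choose a bounded Borel fundamental domain $\mathcal D$, and normalize the measure so that $\mathcal D$ has mass $1$. We identify $\ell^p(G)$ with the functions in $L^p(X)$ that are constant on each $g\mathcal D$. Let $\Pi$ be the operator of averaging over these sets, and let $P=e^{-L_X}$.

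We use three standard local facts.
\begin{enumerate}[label=\textup{(L\arabic*)},leftmargin=*]
\item\label{it.L1} The kernel of $P$ is continuous and positive, $P1=1$, and $\sup_x\int e^{d(x,y)}P(x,dy)<\infty$.
\item\label{it.L2} For $1<p<\infty$,
\[
\norm{\partial u}_p\leq C\bigl(\norm{L_Xu}_p+\norm{u-\Pi u}_p+\norm{\nabla\Pi u}_p\bigr),\qquad\norm{\partial u}_p\leq C\norm{(1+L_X)^{1/2}u}_p.
\]
\item\label{it.L3} Let $\varphi$ be a compactly supported Lipschitz function with $\sum_g\varphi(g^{-1}\cdot)=1$, and let $Jv=\sum_gv(g)\varphi(g^{-1}\cdot)$. Then $\norm{\partial Jv}_q+\norm{Jv-v}_q\leq C\norm{\nabla v}_q$.
\end{enumerate}
The first bound in \ref{it.L2} is the interior $W^{2,p}$-estimate (edgewise on a graph), applied to $u-\Pi u(g)$ near $g\mathcal D$ and summed over $g$. The second follows from the same estimate by complex interpolation, using Lemma~\ref{l.semi}(3).

The next lemma uses the splitting technique of \cite{Num78}.

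\begin{lemma}\label{l.discrete}
There is an admissible measure $\mu$ on $G$ such that, for $1<p<\infty$,
\begin{align}
\norm{u-\Pi u}_p&\leq C\bigl(\norm{L_Xu}_p+\norm{\nabla\Pi u}_p\bigr)&&\text{for }u\in\Dom(L_X)\cap L^p(X),\label{e.osc}\\
\norm{L_\mu^{1/2}\Pi u}_p&\leq C\norm{L_X^{1/2}u}_p&&\text{for }u\in\Dom(L_X^{1/2})\cap L^p(X).\label{e.half}
\end{align}
\end{lemma}
\begin{proof}
For small $\varepsilon>0$, the operator $P'=P-\varepsilon\Pi$ has a positive symmetric kernel, and $P'1=1-\varepsilon$. Put $Z=(1-P')^{-1}$. The operator $\varepsilon\Pi Z\Pi$ is symmetric, Markov and $G$-invariant, so it is given by a symmetric probability measure $\mu$ with full support. By \ref{it.L1}, $\sup_x\int e^{cd(x,y)}P'(x,dy)<1$ for small $c$. Since $X$ is quasi-isometric to $G$, the measure $\mu$ is admissible.

From $1-P'=1-P+\varepsilon\Pi$ we obtain
\begin{equation}\label{e.split}
u=Z(1-P)u+\varepsilon Z\Pi u.
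\end{equation}
For $v\in\ell^p(G)$, Jensen's inequality gives
\[
\norm{\varepsilon Zv-v}_p^p\leq\sum_g\mu(g)\norm{(g-1)v}_p^p\leq C\norm{\nabla v}_p^p.
\]
Together with $\norm{(1-P)u}_p\leq\norm{L_Xu}_p$, this proves \eqref{e.osc}.

Applying $\Pi$ to \eqref{e.split} gives $L_\mu\Pi=\Pi Z(1-P)$. Hence $(\delta+L_\mu)\Pi(\delta+L_X)^{-1}$ is bounded on $L^p$, uniformly in $\delta>0$. Apply the three lines theorem to $e^{z^2}(\delta+L_\mu)^z\Pi(\delta+L_X)^{-z}$ on the strip $0\leq\operatorname{Re}z\leq1$, bounding the imaginary powers by Lemma~\ref{l.semi}(3). Taking $z=\frac12$ and letting $\delta\to0$ gives \eqref{e.half}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
The inequality $\R{2}$ follows from the energy identity. The standard duality argument shows that $\R{p}$ implies $\RR{p/(p-1)}$; in the case \ref{it.F1}, one writes each $g-1$ as a sum of $|g|$ translates of the operators $s-1$. So it suffices to prove $\R{p}$ for $2<p<p_*$, and to disprove $\RR{q}$ for $1<q\leq\alpha$.

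For $\R{p}$, let $f\in L^p\cap L^2$ and $u=(\delta+L)^{-1/2}f$. By Lemma~\ref{l.semi}(3), $\norm{L^{1/2}u}_p\leq C\norm f_p$. By Fatou's lemma as $\delta\to0$, it is enough to show that $\norm{\partial u}_p\leq C\norm{L^{1/2}u}_p$. Propositions~\ref{p.riesz} and~\ref{p.reverse} therefore settle the case \ref{it.F1}.

In the case \ref{it.F2}, we split $u=(1-P)u+Pu$, as in \cite{Che15,BCC26}. By \ref{it.L2} and Lemma~\ref{l.semi}(3), $\norm{\partial(1-P)u}_p\leq C\norm{L_X^{1/2}u}_p$. By \ref{it.L2}, Lemma~\ref{l.discrete} and Proposition~\ref{p.riesz},
\begin{align*}
\norm{\partial Pu}_p&\leq C\bigl(\norm{L_XPu}_p+\norm{\nabla\Pi Pu}_p\bigr)\\
&\leq C\bigl(\norm{L_XPu}_p+\norm{L_\mu^{1/2}\Pi Pu}_p\bigr)\leq C\norm{L_X^{1/2}u}_p.
\end{align*}
This proves $\R{p}$. Finally, suppose that $\RR{q}$ holds on $X$. For finitely supported $v$, \eqref{e.half} and \ref{it.L3} give
\[
\norm{L_\mu^{1/2}v}_q\leq\norm{L_\mu^{1/2}\Pi Jv}_q+C\norm{v-Jv}_q\leq C\norm{\partial Jv}_q+C\norm{v-Jv}_q\leq C\norm{\nabla v}_q.
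\]
Proposition~\ref{p.reverse} then forces $q>\alpha$.
\end{proof}

\subsection{Example: coverings of a surface of genus two}

\begin{example}\label{ex.surface}
Let $Y$ be a closed connected manifold whose fundamental group maps onto the free group of rank two, for instance the orientable surface of genus two. Given $p_*\in(2,\infty)$, the group $G$ of Theorem~\ref{t.main} is a quotient of $\pi_1(Y)$. Let $X$ be the corresponding regular covering, with the lift of any Riemannian metric on $Y$.

By \cite{CJLL26}, $\R{p}$ holds on $X$ for $1<p\leq2$, and hence $\RR{q}$ holds for $q\geq2$. Together with Theorem~\ref{t.main}, this proves \eqref{e.ranges}. In particular, the regular coverings of a single closed hyperbolic surface realize every critical exponent in $(2,\infty)$.
\end{example}

\appendix
\section{Useful facts}\label{s.app}

\begin{lemma}\label{l.semi}
Let $(e^{-tL})_{t\geq0}$ be a symmetric Markov semigroup on a $\sigma$-finite measure space, and let $1<p<\infty$. The following hold, with constants independent of the semigroup.
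\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item $e^{-tL}$ is a contraction on $L^p$ for complex $t$ with $|\arg t|<\frac\pi2\bigl(1-|\frac2p-1|\bigr)$.
\item Put $f_{k,t}=(tL)^ke^{-tL}f$. Then $\norm{\sup_t|f_{k,t}|}_p\leq C_{p,k}\norm f_p$ for integers $k\geq0$, and $\norm{(\int_0^\infty|f_{k,t}|^2\frac{dt}t)^{1/2}}_p\leq C_{p,k}\norm f_p$ for $k\geq1$. Consequently, $\int_0^\infty\norm{f_{k,t}}_p^p\frac{dt}t\leq C_{p,k}\norm f_p^p$ for $p\geq2$ and $k\geq1$.
\item Suppose that $L$ is injective, that $\vartheta>\pi|\frac1p-\frac12|$, and that $\varphi$ is bounded and holomorphic on the sector $|\arg\lambda|<\vartheta$. Then $\norm{\varphi(L)}_{p\to p}\leq C_{p,\vartheta}\sup|\varphi|$.
\end{enumerate}
\end{lemma}
Assertions (1) and (2) are in \cite[Chapters~III--IV]{Ste70}, and (3) is in \cite{Cow83}.

\begin{lemma}\label{l.mart}
Let $\E_0=1,\E_1,\E_2,\dots$ be the averaging operators of increasingly coarse partitions of a countable set into finite sets. Put $d_j=\E_{j-1}-\E_j$, and let $1<p<\infty$. The following hold, with constants depending only on $p$.
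\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item \textup{(Burkholder)} For all choices of signs, $\norm{\sum_j\pm d_jF}_p\asymp\norm{(\sum_j|d_jF|^2)^{1/2}}_p\leq C\norm F_p$.
\item \textup{(Doob, Stein)} $\norm{\sup_j|\E_jF|}_p\leq C\norm F_p$, and $\norm{(\sum_i|\E_{j_i}F_i|^2)^{1/2}}_p\leq C\norm{(\sum_i|F_i|^2)^{1/2}}_p$ for all indices $j_i$.
\item \textup{(Garsia)} If $p>2$ and $\E_jF\to0$ in $\ell^p$, then $\norm F_p\leq C\norm{\sup_j(\E_j|F-\E_{j+1}F|^2)^{1/2}}_p$.
\end{enumerate}
\end{lemma}
See \cite[Chapters~II--III]{Gar73} and \cite[Chapter~IV]{Ste70}. The inequalities there are stated on probability spaces. One applies them on each set of the $n$-th partition and lets $n\to\infty$.

\end{document}
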